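\documentclass[11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage[margin=1.2in]{geometry}
\usepackage{microtype}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\Area}{\operatorname{Area}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\artanh}{\operatorname{artanh}}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}

\title[The Cheeger constant of convex surfaces]{A sharp bound on the Cheeger constant of convex surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  We prove that the round sphere has the largest Cheeger constant among closed convex surfaces of given area. In the smooth case, a nonnegatively curved two-sphere of area $A$ can be bisected by a curve of length at most $\sqrt{\pi A}$, and by a shorter one unless it is round. This solves P\'olya's fence problem for convex surfaces. The proof combines the Fiala--Hartman inequality with an average of a curvature potential.
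\end{abstract}

\maketitle

\section{Introduction}

By a \emph{closed convex surface} we mean either the boundary of a three-dimensional convex body or the double of a planar one, with the induced length metric. The \emph{Cheeger constant} of such a surface, of area $A$, is
\[
  h=\inf_E\frac{\mathcal H^1(\partial E)}{\min\{\Area(E),\,A-\Area(E)\}},
\]
where $E$ runs over the closed subsets with $0<\Area(E)<A$. How large can $h$ be when $A$ is given? Hersch~\cite{Hersch} showed that the round metric maximises the first eigenvalue of the Laplacian among two-spheres of given area. The corresponding statement for the Cheeger constant is
\begin{equation}\label{eq:conj}
  h^2A\leq4\pi\approx12.57,
\end{equation}
with equality for the round sphere. It holds for every surface that can be cut into two parts of equal area by a curve of length at most $\sqrt{\pi A}$. In this form the question is the analogue, for closed surfaces, of P\'olya's problem~\cite{Polya} of finding the planar convex body of given area whose shortest bisecting curve is longest. The planar problem was solved by Esposito, Ferone, Kawohl, Nitsch and Trombetti~\cite{EFKNT}. To our knowledge \eqref{eq:conj} has remained open, even for convex surfaces.

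For arbitrary Riemannian two-spheres, Papasoglu~\cite{Papasoglu} proved $h^2A\leq256$, and Hersch's theorem combined with Cheeger's inequality~\cite{Cheeger} gives $h^2A\leq32\pi\approx100.5$; see~\cite{BalacheffSabourau}. When the curvature is nonnegative, comparison with the Euclidean plane~\cite{MorganJohnson} gives $h^2A\leq8\pi\approx25.13$. In that case a shortest closed geodesic is simple~\cite{CalabiCao}, and its parallel curves are no longer than it is. Its length $\ell$ satisfies $\ell^2\leq\pi A$ when the curvature is $0.831$-pinched, by a theorem of Abbondandolo, Bramham, Hryniewicz and Salom\~ao~\cite{ABHS}, so \eqref{eq:conj} holds for such metrics. This route is closed in general, because $\ell^2/A$ approaches $2\sqrt3>\pi$ on smoothings of the doubled equilateral triangle. We prove \eqref{eq:conj} for all convex surfaces.

\begin{theorem}\label{thm:main}
  The Cheeger constant $h$ and the area $A$ of any closed convex surface satisfy
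  \[
    h^2A\leq4\pi.
  \]
\end{theorem}

Most of the work concerns smooth surfaces, for which we obtain a bisecting curve and the case of equality. Let $I(a)$ denote the least perimeter of a subset of area $a$. On a smooth closed surface it is attained by a region bounded by finitely many disjoint smooth closed curves~\cite{Morgan}, and $h\leq2I(A/2)/A$.

\begin{theorem}\label{thm:smooth}
  Let $M$ be a smooth Riemannian two-sphere of area $A$ whose Gaussian curvature is nonnegative. Then $I(A/2)^2\leq\pi A$, and consequently $h^2A\leq4\pi$. In either inequality, equality holds if and only if the curvature is constant.
\end{theorem}

Both theorems are proved in Section~\ref{sec:proof}. The plan comes from Stehl\'{\i}k's recent isodiametric inequality~\cite{Stehlik}: average a curvature potential over a family of fixed scale, so that it separates under Fubini's theorem, and let the Fiala--Hartman inequality handle the difference between that scale and the true one. Our family consists of the hemispheres of a conformal parametrisation. Averaging over great circles is due to Pu~\cite{Pu}, and the normalisation of the parametrisation to Hersch~\cite{Hersch}. Section~\ref{sec:stehlik} compares our argument with Stehl\'{\i}k's, and Section~\ref{sec:fractions} extends the sharp bound to area fractions near one half. We do not decide whether \eqref{eq:conj} holds when the curvature changes sign.

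\section{The proof}\label{sec:proof}

Let $M$ satisfy the hypotheses of Theorem~\ref{thm:smooth}, and write $K\geq0$ for its curvature, so that $\int_MK\,dA=4\pi$.

We use the Fiala--Hartman inequality~\cite{Fiala,Hartman} in the following form. Let $N$ be any smooth Riemannian two-sphere, let $p\in N$, and let $R$ be the largest distance from $p$. There is a right-continuous function $\ell\geq0$ on $[0,R)$, equal for almost every $t$ to the length of the distance circle $\partial B(p,t)$, such that
\begin{equation}\label{eq:FH}
  \ell(t_2)-\ell(t_1)\leq\int_{t_1}^{t_2}\Bigl(2\pi-\int_{B(p,t)}K\,dA\Bigr)dt,
  \qquad 0\leq t_1<t_2<R.
\end{equation}
See~\cite[Section~2]{BerardCastillon} for open surfaces, and the proof of~\cite[Proposition~3]{Stehlik} for the passage to spheres. No assumption on the sign of the curvature is involved. The next statement is the classical way of integrating \eqref{eq:FH}, going back to Bol~\cite{Bol} and Fiala.

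\begin{proposition}[Bol, Fiala, Hartman]\label{prop:FH}
  Let $\Omega\subset M$ be a closed disc with smooth boundary. Let $L$ be the length of its boundary, $a$ its area, and $\kappa=\int_\Omega K\,dA$. Then for every $0<b<A$,
  \begin{equation}\label{eq:tangent}
    I(b)^2\leq L^2+2(\kappa-2\pi)(a-b).
  \end{equation}
\end{proposition}

\begin{proof}
  Replacing $\Omega$ by the complementary disc and $b$ by $A-b$ changes neither side, so we may assume $b\geq a$.

  We first turn $\partial\Omega$ into a distance circle. In Fermi coordinates along $\partial\Omega$ the metric is $dt^2+J(t,\theta)^2d\theta^2$, with $\theta\in\mathbb R/2\pi\mathbb Z$ and $t>0$ outside $\Omega$. Extend $J$ from small $t\geq0$ to a smooth positive function of $t>-1$ which equals $1+t$ near $t=-1$. Replacing $\Omega$ by the resulting disc, with centre $p$, gives a smooth sphere $N$. Every point of $\partial\Omega$ is at distance $1$ from $p$, so outside the new disc the distance from $p$ is $1+\dist(\cdot,\Omega)$. By Gauss--Bonnet, the new disc has total curvature $\kappa$.

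  Put $\Omega_t=\{\dist(\cdot,\Omega)\leq t\}\subset M$, $\lambda(t)=\ell(1+t)$ and $k=2\pi-\kappa$. Then $\lambda(0)=L$, and the coarea formula gives $\Area(\Omega_t)=a+\int_0^t\lambda$. Since $K\geq0$ outside the disc, \eqref{eq:FH} shows that $d\lambda\leq k\,dt$ as measures. Hence
  \[
    d(\lambda^2)=\bigl(\lambda(t)+\lambda(t-)\bigr)\,d\lambda\leq2k\lambda\,dt,
    \qquad\text{so}\qquad
    \lambda(t)^2\leq L^2+2k\bigl(\Area(\Omega_t)-a\bigr).
  \]
  The perimeter of $\Omega_t$ is at most $\lambda(t)$ for almost every $t$. The same then holds for every $t$, by lower semicontinuity of perimeter and right-continuity of $\lambda$. Choosing $t$ with $\Area(\Omega_t)=b$ gives \eqref{eq:tangent}.
\end{proof}

Let $(S^2,g_0)$ be the unit sphere in $\mathbb R^3$, let $\sigma$ be its area measure normalised to have mass $1$, and write $\av f=\int f\,d\sigma$. By uniformisation we may identify $M$ with $(S^2,\rho^2g_0)$ for a smooth function $\rho>0$. Put
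\[
  w=\log\rho,\qquad m=K\rho^2=1-\Delta w,\qquad c=\av\rho,\qquad V=\av{(\rho-c)^2},
\]
where $\Delta$ is the round Laplacian. Thus $A=4\pi\av{\rho^2}$, and $m\,d\sigma$ is the curvature measure divided by $4\pi$. By Hersch's lemma~\cite{Hersch}, every probability measure with a smooth density has an image under a M\"obius transformation whose centre of mass is the origin. We may therefore choose the identification so that
\begin{equation}\label{eq:balance}
  m\geq0,\qquad\av m=1,\qquad\int_{S^2}y\,m(y)\,d\sigma(y)=0.
\end{equation}
As a function of $x$, $\log(1-x\cdot y)$ has Laplacian $4\pi\delta_y-1$. So $w(x)$ differs by a constant from $-\int\log(1-x\cdot y)\,m(y)\,d\sigma(y)$. Theorem~\ref{thm:smooth} is invariant under scaling, and we scale $M$ so that this constant is zero.

\begin{lemma}\label{lem:harnack}
  We have $\rho\geq1$ everywhere. If $c\geq2$, then $V\geq\frac34c^2$.
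\end{lemma}

\begin{proof}
  Jensen's inequality and \eqref{eq:balance} give
  \[
    w(x)\geq-\log\int_{S^2}(1-x\cdot y)\,m(y)\,d\sigma(y)=0.
  \]
  Also $\av w=-\frac12\int_{-1}^1\log(1-t)\,dt=1-\log2<\frac13$. Put $u=\rho-1\geq0$ and $b=\av u=c-1$. From $\log(1+u)\geq2u/(2+u)$ we get $u^2\leq w\,(u+\frac12u^2)$. By Cauchy--Schwarz,
  \[
    b^2\leq\av w\,\av{u+\tfrac12u^2}\leq\tfrac13\bigl(b+\tfrac12V+\tfrac12b^2\bigr),
  \]
  that is, $V\geq5b^2-2b$. If $c\geq2$, then $b\geq1$ and $b\geq c/2$, so $V\geq3b^2\geq\frac34c^2$.
\end{proof}

We need two operators on functions on $S^2$. Let $Ff(e)$ be the mean of $f$ over the great circle orthogonal to $e$, and let $Tf(e)=\int\sgn(e\cdot x)f(x)\,d\sigma(x)$. Let $p_n$ be the Legendre polynomials. By the Funk--Hecke formula~\cite[Section~3.4]{Groemer}, on spherical harmonics of degree $n$ these operators act as multiplication by
\begin{equation}\label{eq:FunkHecke}
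  F:\ p_n(0),\qquad\qquad
  T:\ \begin{cases}p_{n-1}(0)/(n+1)&\text{if $n$ is odd},\\0&\text{if $n$ is even}.\end{cases}
\end{equation}
Here $p_n(0)=0$ for odd $n$, while $|p_n(0)|=1,\frac12,\frac38,\dots$ decreases along the even $n$.

A uniformly random great circle separates two points at angle $\vartheta$ with probability $\vartheta/\pi$. Hence $T^2$ has the kernel $\frac2\pi\arcsin(x\cdot y)$. Our \emph{curvature potential} is the odd function
\[
  P(x)=T^2m(x)=\frac2\pi\int_{S^2}\arcsin(x\cdot y)\,m(y)\,d\sigma(y).
\]

\begin{lemma}\label{lem:average}
  We have
  \begin{equation}\label{eq:average}
    I(A/2)^2\leq4\pi^2\bigl(\av{(F\rho)^2}+2\av{P\rho^2}\bigr).
  \end{equation}
\end{lemma}

\begin{proof}
  For $e\in S^2$, apply Proposition~\ref{prop:FH} with $b=A/2$ to the hemisphere $\{x:x\cdot e\geq0\}$. For this disc,
  \[
    L=2\pi F\rho(e),\qquad\kappa-2\pi=2\pi\,Tm(e),\qquad a-\tfrac12A=2\pi\,T(\rho^2)(e).
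  \]
  Average \eqref{eq:tangent} over $e$. By Fubini's theorem, $\av{Tm\cdot T(\rho^2)}=\av{P\rho^2}$.
\end{proof}

Since $\pi A=4\pi^2\av{\rho^2}$, we must show that the potential term is smaller than $\av{\rho^2}-\av{(F\rho)^2}$. The normalisation \eqref{eq:balance} controls the potential in two ways.

\begin{lemma}\label{lem:potential}
  We have $|P|\leq\frac16$ everywhere, and $\av{P^2}\leq\frac3{16}\av{Pw}$.
\end{lemma}

\begin{proof}
  For $0\leq t\leq1$,
  \[
    \tfrac35t+\tfrac1{10}t^3\leq\tfrac2\pi\arcsin t\leq t
    \qquad\text{and}\qquad 7t-3t^3\leq5.
  \]
  Hence the odd function $\frac2\pi\arcsin t-\frac56t$ has absolute value at most $\frac16$ on $[-1,1]$. By \eqref{eq:balance}, subtracting $\frac56x\cdot y$ from the kernel does not change $P$. This proves the first bound.

  Let $w_n$ be the component of $w$ of degree $n$. For $n\geq1$, the corresponding component of $m$ is $n(n+1)w_n$. In particular $w_1=0$, by \eqref{eq:balance}. So \eqref{eq:FunkHecke} gives
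  \[
    P=\sum_{n\geq3,\ n\text{ odd}}\mu_nw_n,\qquad\mu_n=\frac n{n+1}\,p_{n-1}(0)^2.
  \]
  Now $\mu_3=\frac3{16}$, and $0<\mu_n<\frac9{64}$ for odd $n\geq5$. Therefore
  \[
    \av{P^2}=\sum\mu_n^2\av{w_n^2}\leq\tfrac3{16}\sum\mu_n\av{w_n^2}=\tfrac3{16}\av{Pw}.\qedhere
  \]
\end{proof}

The second bound involves $\log\rho$, whereas \eqref{eq:average} involves $\rho^2$. An elementary inequality connects them.

\begin{lemma}\label{lem:pointwise}
  If $q,r,s$ are real numbers with $|q|\leq\frac16$ and $s-|r|\geq\frac12$, then
  \[
    4q\Bigl(sr+\artanh\frac rs\Bigr)-\frac{64}3q^2\leq\frac{19}{20}r^2+\frac35(s-1)^2.
  \]
\end{lemma}

\begin{proof}
  We have $|\artanh(r/s)|\leq|r|/\sqrt{s^2-r^2}$ and $s^2-r^2\geq s-\frac14$. Hence
  \[
    \Bigl|sr+\artanh\frac rs\Bigr|\leq|r|f(s),\qquad f(s)=s+\bigl(s-\tfrac14\bigr)^{-1/2}.
  \]
  We claim that $f(s)\leq2+\max\{|s-1|,\frac14\}$ for $s\geq\frac12$. This is clear for $s\geq\frac54$. On $[\frac12,\frac34]$ and on $[\frac34,\frac54]$ the right side is affine and $f$ is convex, so it suffices to note that $f(\frac12)=\frac52$, $f(\frac34)<\frac94$ and $f(\frac54)=\frac94$.

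  Since $(2+t)^2\leq5+5t^2$ for all $t$, the claim gives $f(s)^2\leq\frac{81}{16}+5(s-1)^2$. Consequently
  \[
    4|q||r|f(s)\leq\frac{19}{20}r^2+\frac{80}{19}q^2f(s)^2
    \leq\frac{19}{20}r^2+\frac{405}{19}q^2+\frac{400}{19}q^2(s-1)^2.
  \]
  Finally, $\frac{405}{19}<\frac{64}3$ and $\frac{400}{19}\cdot\frac1{36}<\frac35$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:smooth}]
  Let $\rho_\pm(x)=\frac12(\rho(x)\pm\rho(-x))$ be the even and odd parts of $\rho$, and put
  \[
    X=\av{\rho_-^2},\qquad Y=\av{(\rho_+-c)^2},\qquad\text{so that}\qquad V=X+Y.
  \]
  By \eqref{eq:FunkHecke}, $\av{(F\rho)^2}\leq c^2+\frac14Y$. Thus
  \begin{equation}\label{eq:gain}
    \av{\rho^2}-\av{(F\rho)^2}\geq X+\tfrac34Y.
  \end{equation}
  Since $P$ is odd, $2\av{P\rho^2}=4\av{P\rho_+\rho_-}$. We show that
  \begin{equation}\label{eq:loss}
    4\av{P\rho_+\rho_-}\leq\tfrac{19}{20}X+\tfrac35Y.
  \end{equation}

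  Suppose that $c\leq2$. Put $s=\rho_+/c$ and $r=\rho_-/c$. By Lemma~\ref{lem:harnack}, $s-|r|\geq1/c\geq\frac12$. The odd part of $w$ is $\artanh(r/s)$, so Lemma~\ref{lem:potential} gives
  \[
    4\av{P\artanh(r/s)}-\tfrac{64}3\av{P^2}\geq0.
  \]
  Add this quantity to $4\av{Psr}$, and apply Lemma~\ref{lem:pointwise} at each point with $q=P$. The result is $4\av{Psr}\leq\frac{19}{20}\av{r^2}+\frac35\av{(s-1)^2}$, which is \eqref{eq:loss} divided by $c^2$.

  Suppose instead that $c\geq2$. Then $c^2\leq\frac43(X+Y)$ by Lemma~\ref{lem:harnack}. Using only $|P|\leq\frac16$, we get
  \[
    4\av{P\rho_+\rho_-}\leq\tfrac23\av{\rho_+|\rho_-|}
    \leq\tfrac12X+\tfrac29(c^2+Y)\leq\tfrac{43}{54}X+\tfrac{14}{27}Y,
  \]
  and \eqref{eq:loss} holds again.

  Subtracting \eqref{eq:loss} from \eqref{eq:gain} gives
  \begin{equation}\label{eq:deficit}
    \av{\rho^2}-\av{(F\rho)^2}-2\av{P\rho^2}\geq\frac V{20}.
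  \end{equation}
  Together with Lemma~\ref{lem:average}, this yields
  \[
    I(A/2)^2\leq\pi A-\frac{\pi^2}5V.
  \]
  Both inequalities of the theorem follow. Equality in either one forces $V=0$, so $\rho$ is constant and $M$ is round. Conversely, a round sphere gives equality in both, by the spherical isoperimetric inequality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
  Let $\Sigma$ be the surface. If it is the double of a planar convex body $\Omega$, then $A=2\Area(\Omega)$. By~\cite{EFKNT}, some circular arc or segment of squared length at most $\frac4\pi\Area(\Omega)$ bisects $\Omega$. Its double bisects $\Sigma$ and has squared length at most $\frac8\pi A<\pi A$, so $h^2A<4\pi$.

  Otherwise $\Sigma$ bounds a convex body $C\subset\mathbb R^3$. Choose convex bodies $C_j\to C$ which contain $C$ in their interiors and have smooth boundaries of positive curvature; see~\cite[Section~3.4]{Schneider}. The areas $A_j$ of their boundaries tend to $A$. By Theorem~\ref{thm:smooth}, $\partial C_j$ is the union of two closed regions $E_j$ and $E_j'$, each of area $A_j/2$, which meet along a curve $\gamma_j$ of length at most $\sqrt{\pi A_j}$.

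  The nearest-point map $\nu\colon\partial C_j\to\Sigma$ is $1$-Lipschitz and onto. Its fibre over $x$ is homeomorphic to the set of outer unit normals of $C$ at $x$, and is therefore connected. The compact sets $E=\nu(E_j)$ and $E'=\nu(E_j')$ cover $\Sigma$, and each has area at most $A_j/2$. So both $E$ and its complement have area at least $A-A_j/2$. A point of $\partial E$ lies in $E\cap E'$. Its fibre then meets both $E_j$ and $E_j'$, and hence meets $\gamma_j$. Thus $\partial E\subset\nu(\gamma_j)$, and for large $j$,
  \[
    h\leq\frac{\sqrt{\pi A_j}}{A-A_j/2}.
  \]
  The right side tends to $\sqrt{4\pi/A}$.
\end{proof}

\section{Relation with Stehl\'{\i}k's estimate}\label{sec:stehlik}

Stehl\'{\i}k~\cite{Stehlik} proves that a convex surface of diameter $D$ has $A\leq\frac{2\pi}3D^2$. He averages the potential $\int_MK(q)(D-d(p,q))^2\,dA(q)$ over the centre $p$. Because the scale $D$ does not depend on $p$, the order of integration can be exchanged, and Bishop--Gromov comparison is applied at the point $q$ that carries the curvature.

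That argument can be transferred to our problem directly. Write $a_p(q)=\Area(B(p,d(p,q)))$. Integrating \eqref{eq:FH} as in Proposition~\ref{prop:FH}, but keeping the curvature term, gives
\[
  I(a)^2\leq4\pi a-2\int_MK(q)\bigl(a-a_p(q)\bigr)_+\,dA(q).
\]
Since $B(p,d(p,q))\subset B(q,2d(p,q))$, Bishop--Gromov comparison gives $a_p(q)\leq4a_q(p)$. For a uniformly random $p$, the number $a_q(p)$ is uniform on $[0,A]$. Averaging over $p$ therefore yields
\begin{equation}\label{eq:direct}
  I(a)^2\leq4\pi a-\frac{\pi a^2}A.
\end{equation}
This gives $h^2A\leq7\pi$, which improves on $8\pi$ but is not sharp. The loss occurs when $p$ and $q$ are exchanged.

With conformal hemispheres the exchange is exact, since $x$ lies in the hemisphere centred at $e$ precisely when $e$ lies in the one centred at $x$. The price is that a hemisphere need not bisect the area. Proposition~\ref{prop:FH} repairs this at a cost proportional to the product of the imbalances in area and in curvature. The average of that product is the potential term in \eqref{eq:average}, which is of second order at the round metric.

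\section{Other area fractions}\label{sec:fractions}

On a round sphere, $I(\alpha A)^2=4\pi\alpha(1-\alpha)A$ for every $0<\alpha<1$. The margin in \eqref{eq:deficit} shows that this remains an upper bound on an interval of fractions which does not depend on the surface.

\begin{proposition}\label{prop:fractions}
  There is an absolute constant $\eta>0$ such that every $M$ as in Theorem~\ref{thm:smooth} satisfies
  \[
    I(\alpha A)^2\leq4\pi\alpha(1-\alpha)A\qquad\text{for }\bigl|\alpha-\tfrac12\bigr|\leq\eta,
  \]
  with equality only if $M$ is round.
\end{proposition}

\begin{proof}
  Keep the normalisations of Section~\ref{sec:proof}. Put $z=1-2\alpha$ and $H_e=\{x:x\cdot e\geq z\}$, so that $\sigma(H_e)=\alpha$. Let $F_zf(e)$ be the mean of $f$ over $\partial H_e$, and let
  \[
    T_zf(e)=2\int_{H_e}\bigl(f-\av f\bigr)\,d\sigma,\qquad P_z=T_z^2m.
  \]
  For $z=0$ these are $F$, $T$ and $P$. Apply Proposition~\ref{prop:FH} to $H_e$ with $b=\alpha A$, and average over $e$. The mean area of the caps is $\alpha A$, so we obtain
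  \begin{gather*}
    4\pi\alpha(1-\alpha)A-I(\alpha A)^2\geq4\pi^2\delta_z,\\
    \delta_z=(1-z^2)\bigl(\av{\rho^2}-\av{(F_z\rho)^2}\bigr)-2\av{P_z\rho^2}.
  \end{gather*}
  By \eqref{eq:deficit}, $\delta_0\geq V/20$. It is enough to prove that $\delta_z-\delta_0=o(1)V$, where $o(1)$ denotes quantities that tend to $0$ with $z$, uniformly in $M$.

  In degree $n\geq1$, the Funk--Hecke formula shows that $F_z$ has multiplier $p_n(z)$, and that the map $w\mapsto P_z$ has multiplier
  \[
    n(n+1)\Bigl(\int_z^1p_n\Bigr)^2=\frac{(1-z^2)^2p_n'(z)^2}{n(n+1)}.
  \]
  On $|z|\leq\frac12$ we have $p_n(z)=O(n^{-1/2})$ and $p_n'(z)=O(n^{1/2})$ uniformly~\cite[Theorem~8.21.8]{Szego}. So both multipliers are continuous at $z=0$, uniformly in $n$. In particular, the first term of $\delta_z$ differs from that of $\delta_0$ by $o(1)V$.

  Let $Q=P_z-P$, a function of mean zero. Since $\rho\geq1$ and $c\geq1$, we have $|w-\log c|\leq|\rho-c|$, and therefore $\av{Q^2}=o(1)V$. The kernel of $T_z^2$ is $4(\sigma(H_x\cap H_y)-\alpha^2)$, which converges uniformly as $z\to0$. Hence also $\max|Q|=o(1)$. Now
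  \[
    \av{Q\rho^2}=2c\av{Q(\rho-c)}+\av{Q(\rho-c)^2}.
  \]
  The last term is $o(1)V$. The term before it is at most $2c\av{Q^2}^{1/2}V^{1/2}$ in absolute value. This is $o(1)V$ if $c\leq2$, by the bound on $\av{Q^2}$. It is also $o(1)V$ if $c\geq2$, because then $c^2\leq\frac43V$ and $\max|Q|=o(1)$.
\end{proof}

We do not know whether Proposition~\ref{prop:fractions} holds for all $\alpha$; for the remaining fractions we have only the weaker bound \eqref{eq:direct}. The corresponding planar question is the convex body isoperimetric conjecture, discussed in~\cite{WangWang}.

\section*{Use of AI}

The results and the text of this paper were produced by an AI assistant (Claude, Anthropic).

\end{document}
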